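\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BMM}{{\sf BMM}}
\newcommand{\ZFC}{{\sf ZFC}}
\newcommand{\hg}{0^{\:\mid^{\!\!\!\bullet}}}
\newcommand{\crit}{{\rm crit}}
\newcommand{\lh}{{\rm lh}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\Ult}{{\rm Ult}}
\newcommand{\Col}{{\rm Col}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\claim}[1]{\bigskip\noindent{\bf Claim #1.}}
\newcommand{\pf}{\medskip\noindent{\sc Proof}}
\newcommand{\done}[1]{\hfill$\square$ (#1)}

\begin{document}

\begin{center}
{\Large\bf Bounded Martin's Maximum is as strong as\\[4pt]
an inaccessible limit of strong cardinals}
\end{center}
\begin{center}
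Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We show that Bounded Martin's Maximum ($\BMM$) is equiconsistent with the existence of an inaccessible limit of strong cardinals. This raises Schindler's lower bound to the optimal one, and it refutes his conjecture that $\BMM$ yields an inner model with a Woodin cardinal.
\end{abstract}

\section{Introduction.}

$\BMM$ says that $H_{\omega_2}$ is $\Sigma_1$-elementary in the $H_{\omega_2}$ of every forcing extension which preserves stationary subsets of $\omega_1$. $\BMM^{++}$ says the same with a predicate for the nonstationary ideal. The bounded axioms for proper and for semi-proper forcing have the strength of a reflecting cardinal \cite{GS}. Schindler \cite{S03,S06} proved that $\BMM$ puts every set into an inner model with a strong cardinal, and he conjectured that it gives an inner model with a Woodin cardinal. That conclusion is known under additional hypotheses, such as a precipitous ideal on $\omega_1$ \cite{CS} or a stationary set of witnesses \cite{Zo}. The known upper bound was Woodin's, which uses $\omega+1$ Woodin cardinals \cite[Theorem 10.99]{Wo}. We shall close the gap by proving:

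\begin{thm}\label{lower}
If $\BMM$ holds, then there is an inner model with an inaccessible limit of strong cardinals. If moreover $\hg$ does not exist, then $\omega_2^V$ is such a cardinal in the core model $K$.
\end{thm}

\begin{thm}\label{upper}
If $\delta$ is an inaccessible limit of strong cardinals, then some stationary preserving forcing forces $\delta=\omega_2$ and $\BMM^{++}$.
\end{thm}

Here $\hg$ is the least mouse with a measurable limit of strong cardinals \cite{S02}. So $\BMM$, $\BMM^{++}$, and an inaccessible limit of strong cardinals are equiconsistent. A Woodin cardinal proves the consistency of the last of these. By G\"odel's theorem, therefore, $\BMM$ does not prove that there is an inner model with a Woodin cardinal, unless it is inconsistent. In particular it implies neither $\Delta^1_2$ determinacy nor that the nonstationary ideal is precipitous, two of the questions listed in \cite{Zo}. We also strengthen Schindler's statement about arbitrary sets.

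\begin{cor}\label{allX}
If $\BMM$ holds, then for every set of ordinals $X$ and every ordinal $\xi$ there is an inner model which contains $X$ and has at least $\xi$ strong cardinals.
\end{cor}

The key to Theorem \ref{lower} is Lemma \ref{key}. The plan of contradicting $\BMM$ by an infinite descending chain is Schindler's. We descend in the mouse order rather than in the ordinals, and we replace reshaping by an end-extension property taken from the first step of the covering lemma \cite{MS}. Bounded forcing axioms were used to reflect mice together with a witness to their fullness in \cite{CS}; our witness is a pattern of cofinalities.

The key to Theorem \ref{upper} is Lemma \ref{iter}. Stationary preserving forcings cannot in general be iterated \cite{Sh}, but we show that they can if the iterands are chosen by a discrete Prikry sequence in the style of \cite{Ma,Fu05}. The use of a strong embedding in Claim 11 is modelled on the proofs that antichain sealing is semi-proper (cf.\ \cite{FMS,Wo}), and the bookkeeping is that of \cite{GS}. The result parallels the theorem of \cite{DD,LS} that bounding by canonical functions has the strength of an inaccessible limit of measurable cardinals.

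\section{The proof of the lower bound.}

If $\hg$ exists, then iterating its top extender out of the universe gives the required inner model. So we assume in this section that it does not exist. We write $\delta=\omega_2^V$. Cofinalities are computed in $V$.

Premice are Friedman--Jensen premice below $\hg$, as in \cite{S02}, and a mouse is an iterable premouse. An extender $E$ has index $\lh(E)$, and $\lambda(E)$ is the image of its critical point. Unless stated otherwise, the mice we compare are passive and either satisfy $\ZFC^-$ or have no largest cardinal, and trees on them are $0$-maximal. A tree is {\em above} $\beta$ if all its critical points are $\geq\beta$. We write $\leq^*$ for the mouse order. It is a prewellorder, and $M\leq^*N$ whenever $M$ embeds into an iterate of $N$. If $\mu$ is the largest cardinal of $M$, then $\mu^{+M}$ is the height of $M$.

\begin{defn}
Let $s^M(\kappa)$ be the supremum of the $\lambda(E)$ for total extenders $E$ on the sequence of $M$ with $\crit(E)=\kappa$. We call $\kappa$ {\em strong} in $M$ if $s^M(\kappa)$ is the height of $M$. A cardinal $\beta$ of $M$ is {\em stable} in $M$ if every $\kappa<\beta$ with $s^M(\kappa)\geq\beta$ is strong in $M$.
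\end{defn}

We use the following known facts.\footnote{Some of the sources use Mitchell--Steel indexing, for which see the translation in \cite{Fu11}, or a measurable cardinal, which is removed in \cite{S02,JS}.}

\begin{itemize}
\item[(F1)] If $\zeta>\kappa^{+M}$ is a cardinal of $M$ and $s^M(\kappa)\geq\zeta$, then $\kappa$ is strong in $M|\zeta$. If $\kappa$ is strong in $M|\rho$, then $s^M(\kappa)\geq s^M(\rho)$. Once $E$ has been used in a normal tree, no later model has an extender with critical point in $[\crit(E),\lambda(E))$ and index $\geq\lambda(E)$. Normal trees have unique cofinal branches. (See \cite[\S\S1--2]{S02}.)

\item[(F2)] A premouse is iterable iff its countable elementary substructures are, and for countable premice this is $\Pi^1_2$. So for premice of size $\aleph_1$, iterability is $\Sigma_1$ over $H_{\omega_2}$ in the parameter $\omega_1$. For mice, so is $<^*$.

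\item[(F3)] $K$ is absolute for set forcing, and $\cf(\mu^{+K})\geq|\mu|$ for every $K$-cardinal $\mu\geq\delta$ \cite{S02,MS,JS}.

\item[(F4)] A mouse of size $\aleph_1$ loses its coiteration with $K|\delta$ in fewer than $\delta$ steps \cite{SS}.

\item[(F5)] Fix $\theta>\delta^{+K}$. There is an iterable weasel $K^*$, a soundness witness for $K|\theta$, with the following properties \cite{St,S02}. $K$ embeds into $K^*$ by a map which is the identity on $\theta$. Consider a comparison by least disagreement, of iterable structures or phalanxes, in which a main branch starts at $K^*$, possibly followed by an ultrapower by a set extender. If the other main branch starts at a set premouse, then that side loses. If both branches start at $K^*$, then neither drops, they end in the same weasel, and the two embeddings of $K^*$ agree on $K|\theta$.

\item[(F6)] Let $Q$ be $n$-sound and $\mu^{+Q}\leq\rho_n(Q)$. If $\mu^{+Q}$ is contained in the $\Sigma_{n+1}$-hull of $\mu+1$ and one parameter, then $\cf(\mu^{+Q})=\cf(\rho_n(Q))$ (cf.\ \cite{Ze}).

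\item[(F7)] If the coiteration of $M$ and $N\models\ZFC^-$ is above $\zeta$, and $M$ has a subset of $\zeta$ which is not in $N$, then $N<^*M$.
\end{itemize}

\begin{defn}
A mouse $W$ is {\em alternating} if it has no largest cardinal and, for both $c=\omega$ and $c=\omega_1$, it has cofinally many stable limit cardinals $\mu$ with $\cf(\mu^{+W})=c$.

Let $\beta\leq\delta$ be stable in $K$. A mouse $M$ is {\em $\beta$-suitable} if $M|\beta=K|\beta$, $\beta$ is a stable cardinal of $M$, and $M$ and $K$ have the same strong cardinals below $\beta$.
\end{defn}

\begin{defn}\label{cert}
Let $\alpha<\delta$ be stable in $K$. An {\em $\alpha$-certificate} $c$ consists of $W$, $d$, and $(X_\nu,Z_\nu,\xi_\nu,a_\nu\colon\nu<\omega_1)$ such that:
\begin{itemize}
\item[(a)] $W$ is an $\alpha$-suitable alternating mouse of size $\aleph_1$, $d>\alpha$ is inaccessible in $W$, and $s^W(\kappa)<d$ for all $\kappa\in[\alpha,d)$;
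\item[(b)] $(X_\nu)$ is a continuous chain of countable elementary substructures of $W|d^{+W}$ with union $W|d^{+W}$, and $\alpha\in X_0$;
\item[(c)] $Z_\nu\prec W|d$ is countable, $\xi_\nu\in Z_\nu$ is a limit cardinal of $W$, and $Z_\nu\cap W|\xi_\nu=X_\nu\cap W|d$;
\item[(d)] $a_\nu\in Z_\nu$ is a subset of $\xi_\nu$, and no $A\in X_\nu$ with $A\subseteq d$ has $A\cap X_\nu=a_\nu\cap X_\nu$.
\end{itemize}
We write $M^c_\nu$ for the transitive collapse of the hull of $\alpha\cup Z_\nu$ in $W|d$.
\end{defn}

\begin{lemma}\label{key}
Assume $\BMM$, and suppose that the strong cardinals of $K$ below $\delta$ are bounded in $\delta$. Then there is an $\alpha$ such that an $\alpha$-certificate exists, and for every $\alpha$-certificate $c$ there is an $\alpha$-certificate $c'$ with $M^{c'}_\nu<^*M^c_\nu$ for club many $\nu$.
\end{lemma}

\pf\ of Theorem \ref{lower} from Lemma \ref{key}. As $\delta$ is regular, it suffices to see that it is a limit of strong cardinals of $K$. If it is not, the lemma gives certificates $c_0,c_1,\dots$ with $M^{c_{n+1}}_\nu<^*M^{c_n}_\nu$ for all $\nu$ in a club $C_n$. Any $\nu\in\bigcap_nC_n$ contradicts the well-foundedness of $<^*$. \done{Theorem \ref{lower}}

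\bigskip
\pf\ of Lemma \ref{key}. The boundedness hypothesis is not used until after Claim 6. We first use $\BMM$ to produce alternating mice.

\claim{1} (Reflection) Let $\alpha'<\delta\leq\tau$. Let $\varphi$ be $\Sigma_1$ and $z\in H_{\omega_2}$, and suppose that some stationary preserving forcing forces $\varphi(K|\tau,z)$. Then there are an alternating mouse $W\triangleright K|\alpha'$ of size $\aleph_1$ and an ordinal $\bar\tau$ such that $\varphi(W|\bar\tau,z)$ holds, and $(W,\bar\tau)$ satisfies the same $\Sigma_{100}$ formulas with parameters from $K|\alpha'$ as $(K,\tau)$.

\pf. First force $\varphi(K|\tau,z)$. In the extension, choose strong limit cardinals $\tau<\mu_0<\mu_1<\cdots$ of cofinality $\omega_1$ with $K|\mu_n\prec_{\Sigma_{100}}K$. Each $\mu_n$ is stable in $K$, and $\mu_n^{+K}=\mu_n^+$ by (F3).

Now iterate in length $\omega$, forcing at step $n$ with $\Col(\omega_1,\mu_{2n})$ and then with Namba forcing. The collapse forces ${\sf CH}$, turns $\mu_{2n}^+$ into $\omega_2$, and (for $n>0$) gives $\mu_{2n-1}^+$ cofinality $\omega_1$. Namba forcing gives $\mu_{2n}^+$ cofinality $\omega$. Countably closed forcing is subcomplete, and so is Namba forcing under ${\sf CH}$. Hence the iteration is subcomplete and stationary preserving \cite{Je}.

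In the final model, $K|\sup_n\mu_n$ has the properties required of $W$. By (F2), the existence of such a $W$ is $\Sigma_1$ in $\omega_1$, $z$, $K|\alpha'$, and the relevant type. Apply $\BMM$. \done{Claim 1}

\bigskip
Call a $\beta$-suitable mouse $M$ {\em $\beta$-good} if $\Ult(K^*,E)$ is iterable whenever $\crit(E)<\beta<\lh(E)$ and $E$ is on the sequence of an iterate of $M$ by a tree above $\beta$. By copying, this holds if $M$ embeds into an initial segment of $K^*$ by a map which is the identity on $\beta$.

\claim{2} The coiteration of two $\beta$-good mice is above $\beta$.

\pf. Modify the coiteration by applying every extender with critical point below $\beta$ to $K^*$. Nothing changes until such an extender is used, so suppose that one is. Let $E$ be the first one on its side. Since $\beta$ is stable, $\kappa=\crit(E)$ is strong in $K$.

By (F1), later extenders on this side have critical point $<\kappa$ or $\geq\lambda(E)$. So only finitely many extenders are applied to $K^*$, and the main branch starts with the last of them. The resulting ultrapowers are iterable. For $\Ult(K^*,E)$ this is goodness. If $E'$ is the next such extender, then $\Ult(K^*,E')$ embeds into $\Ult(\Ult(K^*,E),E')$, an iterate of $\Ult(K^*,E)$; and so on. Thus the comparison succeeds.

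If both main branches start at $K^*$, then their first extenders are compatible by (F5), which is impossible in a comparison. Otherwise the other side stays above $\beta$ and loses, by (F5). Its last model then has height $\geq\lh(E)$, and $\kappa$ is strong in it. So it has an extender with critical point $\kappa$ and index $\geq\lambda(E)$. It is an initial segment of the last model on the side of $E$, and this contradicts (F1). \done{Claim 2}

\bigskip
Let $\kappa<\delta$ be stable in $K$. A {\em $\kappa$-hull} is the transitive collapse of
$$\{f(x)\colon f\in Y,\ x<\kappa\},$$
where $\Theta>\theta$ is regular and $Y\prec K^*|\Theta$ is countable with $\kappa\in Y$. Every $\kappa$-hull $H$ is $\kappa$-good. Moreover
\begin{equation}\label{hullcof}
\cf(\mu^{+H})=\omega\quad\mbox{for every cardinal $\mu\geq\kappa$ of $H$},
\end{equation}
because each $f\in Y$ contributes a set of size $\leq\kappa$ in $K^*$. Say that $\gamma<\delta$ {\em captures} $\kappa$ if $\gamma\geq\kappa^{+K}$, $K|\gamma$ is a $\kappa$-suitable model of $\ZFC^-$, and $H<^*K|\gamma$ for every $\kappa$-hull $H$.

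\claim{3} Suppose that $\gamma$ captures $\kappa$, that $F$ is an extender over $K$ with critical point $\kappa$, and that $\Ult(K|\gamma,F)$ is iterable. Then $\Ult(K^*,F)$ is iterable. Hence, if every strong $\kappa<\beta$ is captured by an ordinal below $\alpha'$, then every $\beta$-suitable mouse extending $K|\alpha'$ is $\beta$-good.

\pf. By (F2) it suffices to show that $\Ult(H,F)$ is iterable for every $\kappa$-hull $H$. By Claim 2, the coiteration of $H$ with $K|\gamma$ is above $\kappa$. It gives $k\colon H\to H'\triangleleft R$, where $R$ is an iterate of $K|\gamma$, and $k(A)\cap\kappa=A$ for $A\in{\cal P}(\kappa)\cap H$.

Copy the tree on $K|\gamma$ by $i_F$ to a tree on $\Ult(K|\gamma,F)$, and let $\sigma$ be the last copy map. It agrees with $i_F$ on ${\cal P}(\kappa)\cap H$. Therefore $[a,f]\mapsto\sigma(k(f))(a)$ embeds $\Ult(H,F)$ into the mouse $\sigma(H')$.

For the last statement, let $M$ be such a mouse and let $E$ be as in the definition of goodness. Then $\crit(E)$ is strong, so it is captured by some $\gamma<\alpha'$. And $\Ult(K|\gamma,E)$ embeds into an initial segment of $\Ult(M,E)$, which is an iterate of $M$. \done{Claim 3}

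\bigskip
The next claim is a variant of \cite[Lemma 1.1]{S02}.

\claim{4} Let $R$ be an active mouse with top extender $E$, let $\kappa=\crit(E)$, and let $\zeta\in(\kappa,\lambda(E))$ be a limit cardinal of $R$. Suppose that the other extenders of $R$ with critical point $\kappa$ have indices bounded in $\zeta$. Then every ordinal below $\zeta^{+R}$ has the form $i_E(f)(a)$ with $a\in[\zeta+1]^{<\omega}$.

\pf. Let $\bar R$ be the collapse of the $\Sigma_1$-hull of $\zeta+1$ in $R$. If the claim fails, then the uncollapse map has critical point $\nu=\zeta^{+\bar R}$, which is not a cardinal of $R$. The condensation lemma \cite[Theorem 9.3.2]{Ze} then leaves three possibilities:
\begin{itemize}
\item $\bar R$ is a proper initial segment of $R$;
\item $\bar R$ is the ultrapower of a proper initial segment of $R$ of height $\geq\nu$ by a measure on $\zeta$;
\item $\bar R$ is a proper initial segment of $\Ult(R,E^R_\nu)$.
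\end{itemize}
In the first two cases $R$ has another extender with critical point $\kappa$ and index above $\zeta$. In the third, (F1) applied in the ultrapower shows that $\kappa$ is strong in $R|\zeta$. Each contradicts the hypothesis. \done{Claim 4}

\bigskip
Let $W$ be alternating, $R\models\ZFC^-$, and $W\leq^*R$. Let $W'\trianglelefteq R'$ be the last models of the coiteration. The map $W\to W'$ is cofinal and continuous at successor cardinals, so $W'$ is alternating. Given a stable limit cardinal $\mu'$ of $W'$, let $R_{\mu'}$ be the first model on the main branch of the $R$-side after which all critical points on that branch are $\geq\mu'$.

\claim{5} (Fullness) (a) The main branch of the $R$-side does not drop, and all cardinals of $W'$ are cardinals of $R'$.

(b) Let $i\colon R\to R_{\mu'}$ be the iteration map, and let $\mu$ be least with $i(\mu)\geq\mu'$. Then $\cf(\mu'^{+W'})=\cf(\mu^{+R})$.

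\pf. Among the extenders on the branch to $R_{\mu'}$, only the last one can have $\lambda(E)>\mu'$. In that case $\crit(E)$ is not strong in $W'$, by (F1). As $\mu'$ is stable, Claim 4 applies to $E$. So in any case:
\begin{itemize}
\item[$(*)$] Every ordinal below $\mu'^{+R_{\mu'}}$ has the form $j(f)(a)$, where $j$ is the branch embedding since the last drop, $f$ is one of the functions used in forming its ultrapowers, and $a\in[\mu'+1]^{<\omega}$.
\end{itemize}

(a) Let $o$ be the height of $W'$. Suppose first that some proper initial segment $Q\trianglerighteq W'$ of $R'$ projects below $o$. Take the least such $Q$, and $n$ with $\rho_{n+1}(Q)<o\leq\rho_n(Q)$. By (F6), $\cf(\mu'^{+W'})=\cf(\rho_n(Q))$ for all large $\mu'$. This is absurd, as $W'$ is alternating. So the cardinals of $W'$ are cardinals of $R'$.

Suppose now that the branch drops. If its generators are bounded in $o$, the same argument applies to $Q=R'$. Otherwise let $n$ be its eventual degree. For large $\mu'$ we have $\mu'^{+W'}=\mu'^{+R_{\mu'}}\leq\rho_n(R_{\mu'})$. By $(*)$ and (F6), $\cf(\mu'^{+W'})=\cf(\rho_n(R_{\mu'}))$. This does not depend on $\mu'$, because the branch embeddings are cofinal in $\rho_n$. Again this is absurd.

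(b) By (a), $\mu'^{+W'}=\mu'^{+R_{\mu'}}$. In $(*)$ we may take $f\in R|\mu^{+R}$. For $\gamma<\mu^{+R}$, let $\gamma^*$ be the supremum of the ordinals below $\mu'^{+W'}$ which are obtained with $f\in R|\gamma$. Since $i''\mu\subseteq\mu'$, the set $i''(R|\gamma)$ is covered by a set of size $\mu'$ in $R_{\mu'}$. So $\gamma^*<\mu'^{+W'}$. The map $\gamma\mapsto\gamma^*$ is monotone and cofinal. \done{Claim 5}

\claim{6} $\delta$ is a limit cardinal of $K$. Every $\kappa<\delta$ with $s^K(\kappa)\geq\delta$ is strong in $K$ and is captured.

\pf. Let $\delta_0=\delta$ if $\delta$ is a limit cardinal of $K$, and let $\delta_0$ be its predecessor in $K$ otherwise. Let $B=\{\kappa<\delta_0\colon s^K(\kappa)\geq\delta_0\}$. We show by induction that every $\rho\in B$ is captured and strong.

By (F1) and the induction hypothesis, $\rho$ is stable in $K$, and the strong cardinals below $\rho$ are those in $B\cap\rho$. They are bounded in $\rho$, as we are below $\hg$. Fix $\alpha'\in(\rho,\delta)$ above ordinals capturing them. By Claim 3, any $W$ given by Claim 1 for this $\alpha'$ is $\rho$-good.

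{\em $\rho$ is captured.} Fix such a $W$, and let $H$ be a $\rho$-hull. Their coiteration is above $\rho$, by Claim 2. If $W\leq^*H$, then Claim 5(b) gives $\mu\geq\rho$ with $\cf(\mu^{+H})=\omega_1$, contradicting (\ref{hullcof}). So $H<^*W$. By (F4), $W<^*K|\gamma$ for some $\gamma\in(\alpha',\delta)$ with $K|\gamma\prec K|\delta$. This $\gamma$ captures $\rho$.

{\em $\rho$ is strong.} Suppose not. Let $\kappa_0$ be the least strong cardinal of $K$ above $\rho$, or $\infty$ if there is none. By (F1), $s^K(\kappa)<\kappa_0$ for all $\kappa\in[\rho,\kappa_0)$. In particular $\kappa_0>\delta$. So there is a limit cardinal $\mu^*>\delta$ of $K$ with $s^K(\kappa)<\mu^*$ for all $\kappa\in[\rho,\mu^*)$.

Choose $c\in\{\omega,\omega_1\}$ different from $\cf(\rho^{+K})$. By (F3), $\cf(\mu^{*+K})\geq\omega_2$. We can change this cofinality to $c$ by a stationary preserving forcing, namely Namba forcing on that cofinality or a countably closed collapse. So Claim 1 gives a $\rho$-good alternating $W$ with a stable limit cardinal $\bar\mu>\rho$ such that $\cf(\bar\mu^{+W})=c$, and the strong cardinals of $W$ below $\bar\mu$ are those in $B\cap\rho$.

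Coiterate $W$ with $R=K|\delta$. This coiteration is above $\rho$, and $W$ loses. The image $\mu'$ of $\bar\mu$ has the properties just listed in $W'$. Take $i$ and $\mu$ as in Claim 5(b). Then $\mu\geq\rho$ and $\cf(\mu^{+K})=c$, so $\rho<\mu<\delta_0$. Hence $i(\rho)<\mu'\leq i(\mu)$. As $s^R(\rho)\geq\delta_0$, (F1) shows that $i(\rho)$ is strong in $R_{\mu'}|\mu'=W'|\mu'$. By stability it is strong in $W'$. But $W'$ has no strong cardinal in $[\rho,\mu')$. This contradiction completes the induction.

Finally, suppose that $\delta_0<\delta$. By what we have proved, $\delta_0$ is stable, and Claims 1 and 3 give a $\delta_0$-good alternating $W$. Its coiteration with $K|\delta$ is above $\delta_0$. By Claim 5(b), $\cf(\mu'^{+W'})=\cf(\delta)=\omega_2$ for all large stable limit $\mu'$, which is absurd. \done{Claim 6}

\bigskip
We now use the hypothesis of the lemma. By Claim 6, the stable cardinals of $K$ below $\delta$ form a club in $K$. Fix one, $\alpha$, which is singular in $K$, and which is above all strong $\kappa<\delta$ and above ordinals capturing them. Then $s^K(\kappa)<\delta$ for all $\kappa\in[\alpha,\delta)$. By Claim 3, {\em every $\alpha$-suitable mouse is $\alpha$-good.}

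Let $R_0,R_1$ be premice satisfying $\ZFC^-$. Call $(R_0,R_1,d,a)$ a {\em split} if $d$ is a limit cardinal in both, $d$ is regular in $R_0$, $R_0|d=R_1|d$, and $a\in R_1\setminus R_0$ is a subset of $d$.

\claim{7} Let $(R_0,R_1,d,a)$ be a split. Let $j_0\colon R_0\to R_0'$ and $j_1\colon R_1\to R_1'$ be elementary and agree on $R_0|d$. Suppose that every element of $R_0'$ has the form $j_0(f)(b)$ with ${\rm dom}(f)\in R_0|d$. Then $(R_0',R_1',d',j_1(a)\cap d')$ is a split, where $d'=j_0(d)=\sup j_0''d$.

\pf. We only need to check that $j_1(a)\cap d'\notin R_0'$. Suppose that it equals $j_0(f)(b)$, where the values of $f$ are subsets of $d$. By regularity there is $\gamma<d$ such that distinct values of $f$ differ below $\gamma$. Now $j_0(f)(b)\cap j_0(\gamma)=j_0(a\cap\gamma)$. So there is $x$ with $f(x)\cap\gamma=a\cap\gamma$, and then $j_0(f)(b)=j_0(f(x))$. It follows that $f(x)\cap\gamma'=a\cap\gamma'$ for all $\gamma'<d$. Thus $a\in R_0$, a contradiction. \done{Claim 7}

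\bigskip
Let $\chi$ be large and regular. If $Y\prec H_\chi$ is countable and $R\in Y$ is an $\alpha$-suitable model of $\ZFC^-$, let $R_Y$ be the transitive collapse of the hull of $\alpha\cup(Y\cap R)$ in $R$.

\claim{8} (Domination) Let $c$ be an $\alpha$-certificate. Let $Y\prec H_\chi$ be countable with $c,\alpha,K|\delta\in Y$, and let $\nu=Y\cap\omega_1$. Then $(K|\delta)_Y<^*M^c_\nu$.

\pf. Coiterate $W$ with $K|\delta$, and let $K'$ be the last model on the side of $K|\delta$. By (F4) and Claims 2 and 5, the coiteration is above $\alpha$, neither main branch drops, and $W'$ is a cardinal initial segment of $K'$. So $N=K'_Y$ is $\alpha$-suitable, and $(K|\delta)_Y$ embeds into $N$. It suffices to show that $N<^*M^c_\nu$.

By Definition \ref{cert}(a), the tree on $W$ consists of a tree ${\cal U}$ based on $W|d$, followed by a tree above the image $d'$ of $d$. The last model of ${\cal U}$ agrees with $K'$ below $d'$ and has the same subsets of $d'$ as $K'$.

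Let $\pi$ be the inverse of the collapse of $Y$, and use bars for preimages under $\pi$. We have $Y\cap W|d^{+W}=X_\nu$. Let $R_0$ and $R_1$ be the collapses of $X_\nu$ and $Z_\nu$, and let $a$ be the collapse of $a_\nu$. By Definition \ref{cert}(c) and (d), $(R_0,R_1,\bar d,a)$ is a split.

We may regard $\bar{\cal U}$ as a tree on $R_0$ and also as a tree on $R_1$. Let $R_1'$ be the last model of the latter. By Claim 7 and the previous paragraph, $(\bar K',R_1',\bar d',a')$ is a split for some $a'$.

Copy the tree on $R_1$ by the natural map $R_1\to M^c_\nu$. We obtain an iterate $M'$ of $M^c_\nu$ by a tree above $\alpha$, and a map $\sigma\colon R_1'\to M'$. Since $\alpha$ is singular, all critical points are greater than $\alpha$. So $\sigma$ agrees with $\pi$ on the subsets of $\bar\alpha$. Let $M$ be the collapse of the hull of $\alpha\cup{\rm ran}(\sigma)$ in $M'$. Then $M$ is $\alpha$-suitable and $M\leq^*M^c_\nu$.

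Now $N$ and $M$ are the ultrapowers of $\bar K'$ and $R_1'$ by the same long extender, the one derived from the restriction of $\pi$ to the subsets of $\bar\alpha$. Hence the two ultrapower maps agree on $\bar K'|\bar d'$. By Claim 7 again, we get a split $(N,M,d^*,a^*)$.

No $\kappa\in[\alpha,d^*)$ is strong in $N|d^*=M|d^*$. By (F1), $d^*$ is therefore stable in both mice, with no strong cardinals in $[\alpha,d^*)$. Their coiteration is above $\alpha$ by Claim 2, and so it is above $d^*$. By (F7), $N<^*M\leq^*M^c_\nu$. \done{Claim 8}

\claim{9} Let ${\cal H}\prec H_\chi$ be the union of a continuous $\in$-chain of length $\omega_1$ of countable elementary substructures containing $\alpha$ and $K|\delta^{+K}$. Let $\xi={\cal H}\cap\delta$. Then some $a\in{\cal P}(\xi)\cap K$ is not of the form $A\cap\xi$ with $A\in{\cal H}\cap K$.

\pf. Suppose not. Note that $\xi>\alpha$ is a stable limit cardinal of $K$. Let $\pi$ be the inverse of the collapse of ${\cal H}\cap K|\delta^{+K}$. By condensation, the domain of $\pi$ is an initial segment of $K$. By our supposition it is $K|\xi^{+K}$. Since $\cf(\delta^{+K})\geq\omega_2$, we get $\cf(\xi^{+K})=\omega_1$.

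By (\ref{hullcof}), every $\xi$-hull misses a subset of $\xi$ which is in $K|\xi^{+K}$. So $\xi^{+K}$ captures $\xi$, by Claim 2 and (F7). Let $F$ be the extender of length $\delta$ derived from $\pi$. Then $\Ult(K|\xi^{+K},F)$ embeds into $K|\delta^{+K}$. By Claim 3, $U=\Ult(K^*,F)$ is iterable. Also $i_F(\xi)=\delta$ and $U|\delta=K|\delta$.

Coiterate $K^*$ and $U$, with branch embeddings $j_0$ and $j_1$. All extenders used have index above $\delta$, and by (F1) none has its critical point in $[\alpha,\delta)$. By (F5), $j_0$ and $j_1\circ i_F$ agree on $K|\theta$. So $j_0$ moves $\xi$, and hence $\crit(j_0)<\alpha$. But $j_0$ and $j_1$ agree on $K|\xi$. So the first extenders on the two branches are compatible, a contradiction. \done{Claim 9}

\bigskip
We can now finish. Let $c$ be an $\alpha$-certificate. (To get the first certificate, omit all references to $c$.) Let $T$ be the set of countable $X\prec K|\delta^{+K}$ with $\alpha\in X$ for which there are $Z,\xi,a$ such that:
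\begin{itemize}
\item $X,Z,\xi,a$ satisfy Definition \ref{cert}(c) and (d), with $K$ and $\delta$ in place of $W$ and $d$;
\item the collapse of the hull of $\alpha\cup Z$ in $K|\delta$ is $<^*M^c_{X\cap\omega_1}$.
\end{itemize}

Let $S\subseteq\omega_1$ be stationary, and let $g$ be a finitary function on $K|\delta^{+K}$. Take ${\cal H}\ni g$, $\xi$, and $a$ as in Claim 9. Take a countable $Y\prec H_\chi$ containing ${\cal H},a,c,\alpha,K|\delta$ with $Y\cap\omega_1\in S$. Put
$$X=Y\cap{\cal H}\cap K|\delta^{+K},\qquad Z=Y\cap K|\delta.$$
Then $X$ is closed under $g$, and $X\cap\omega_1\in S$. Clause (c) is clear, and clause (d) follows from the choice of $a$ and the elementarity of $Y$. The last requirement is Claim 8. So $X\in T$.

Thus $T$ is projective stationary. Hence the forcing which adds a continuous $\omega_1$-chain through $T$ is stationary preserving \cite{FJ}. The existence of such a chain, together with its witnesses and the relevant coiterations, is a $\Sigma_1$ statement about $K|\delta^{+K}$ in the parameters $c$ and $\alpha$. Claim 1, with $\tau=\delta^{+K}$ and $\alpha'>\alpha$, now gives an $\alpha$-certificate $c'$. We have $M^{c'}_\nu<^*M^c_\nu$ whenever its $\nu$-th model meets $\omega_1$ in $\nu$. \done{Lemma \ref{key}}

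\bigskip
\pf\ of Corollary \ref{allX}. We may assume that $\xi\leq\sup X$. Call an $X$-premouse {\em large} if it is active and at least $\sup X$ many cardinals are strong up to the critical point of its top extender. It suffices to find a large $X$-mouse, since we can iterate its top extender out of the universe.

Suppose that there is none. Then $K(X)$ exists. The proof of Claim 1 gives a bounded $A\subseteq\omega_2$ and an alternating $A$-mouse $W$ with no large initial segment. As $|A|\leq\aleph_1$, the proof of Theorem \ref{lower} applies unchanged to mice over $A$; all the hulls compared in it contain $A$. So there is a large $A$-mouse. The least one, $R$, is sound and projects to $A$, and it cannot lose its coiteration with $W$. But then the argument for a dropping branch in Claim 5(a) applies to the $R$-side and gives a contradiction. \done{Corollary \ref{allX}}

\section{The proof of the upper bound.}

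Now let $\delta$ be an inaccessible limit of strong cardinals. By recursion on $\alpha\leq\delta$ we define forcings $\PP_\alpha$. For $\alpha<\delta$ we also define a strong cardinal $\kappa_\alpha<\delta$ with $\PP_\alpha\in V_{\kappa_\alpha}$, a $\kappa_\alpha$-complete ultrafilter $U_\alpha$ on a set $I_\alpha\subseteq V_{\kappa_\alpha}$, and $\PP_\alpha$-names $\dot\RR_u$, $u\in I_\alpha$, for stationary preserving forcings. The $\kappa_\alpha$ increase.

For $\beta\leq\alpha$, let $\MM_{\beta\alpha}$ be the following Prikry forcing. A condition consists of a {\em stem} $s$, which is a finite partial function on $[\beta,\alpha)$ with $s(\gamma)\in I_\gamma$, and of sets $Z_\gamma\in U_\gamma$ for the remaining $\gamma\in[\beta,\alpha)$. To extend a condition, we may shrink the sets and add points from them to the stem. A {\em direct} extension keeps the stem. The generic is a sequence $\vec u=(u_\gamma)$. We put
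$$\PP_\alpha=\MM_{0\alpha}*\dot\BB_\alpha,$$
where $\BB_\alpha$ is the revised countable support iteration of $(\dot\RR_{u_\gamma}\colon\gamma<\alpha)$, formed in $V[\vec u\restriction\alpha]$.

We use the Boolean form of this iteration, due to Donder and Fuchs (see \cite{VAS}). The limit at $\alpha$ is the completion of the set of threads which are eventually constant or have a term forcing $\cf(\alpha)=\omega$. Quotients of such an iteration are again of this form.

Fix a bookkeeping which at stage $\alpha$ hands us a $\Sigma_1$ formula $\varphi$, in the language with a predicate for the nonstationary ideal, and a $\PP_\alpha$-name $\dot A$ for a subset of $\omega_1$. Every pair which arises at some stage is to be handed out at some stage. We write $\varphi(A)$ for truth in $H_{\omega_2}$. Stationary preserving forcing preserves $\varphi(A)$.

At stage $\alpha$, let $\kappa=\kappa_\alpha$, and let $b_\alpha$ be the Boolean value in $\PP_\alpha$ of:
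\begin{itemize}
\item[$(\dagger)$] After forcing with $\Col(\omega_1,2^\kappa)$, there is a stationary preserving forcing $\mathbb S$ which forces $\varphi(\dot A)$.
\end{itemize}
Choose a name $\dot\RR$ which $b_\alpha$ forces to be $\Col(\omega_1,2^\kappa)*\dot{\mathbb S}$ for such an $\mathbb S$. Choose $\lambda$ much larger than the rank of $\dot\RR$, and $j\colon V\to N$ with $\crit(j)=\kappa$, $j(\kappa)>\lambda$, and $V_\lambda\subseteq N$.

Let $I_\alpha$ be the set of $\PP_\alpha$-names $u\in V_\kappa$ such that $b_\alpha$ forces: ``$u$ is a stationary preserving forcing which forces $\varphi(\dot A)$ and collapses $|\PP_\alpha|$ to $\omega_1$.'' Then $\dot\RR\in j(I_\alpha)$, and we put
$$U_\alpha=\{Z\subseteq I_\alpha\colon\dot\RR\in j(Z)\}.$$
Finally, $\dot\RR_u$ names $u$ if $b_\alpha\in G_\alpha$, and $\Col(\omega_1,2^\kappa)$ otherwise. This completes the recursion.

\claim{10} (Prikry property) The following hold for $\MM_{\beta\alpha}$, in $V$ and in any extension by a forcing of size $<\kappa_\beta$.

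(a) Direct extension is ${<}\kappa_\beta$-closed. Every name for an element of a given set of size $<\kappa_\beta$ is decided by a direct extension.

(b) If $\alpha$ is inaccessible and $\kappa_\gamma<\alpha$ for all $\gamma<\alpha$, then every name for an ordinal below $\alpha$ is bounded below $\alpha$ by a direct extension.

\pf. Closure is clear. Work below a given condition. Call a stem {\em bad} if no condition with that stem decides the name (in (b), bounds it).

Let $s$ be bad and $\gamma\notin{\rm dom}(s)$. Then $s\cup\{(\gamma,u)\}$ is bad for $U_\gamma$-almost all $u$. Otherwise choose a witness for almost every $u$. By completeness, we may assume that the witnesses agree below $\gamma$ and, in (a), give the same value. Intersecting their sets above $\gamma$ gives a witness for $s$.

Suppose that the given stem $s_0$ is bad. For each $\gamma$, fewer than $\kappa_\gamma$ stems are obtained from $s_0$ by adding points below $\gamma$. So we can shrink the sets until every stem they allow is bad. This contradicts density. \done{Claim 10}

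\bigskip
Thus $\MM_{\beta\alpha}$ adds no bounded subsets of $\kappa_\beta$, and in case (b) it keeps $\alpha$ inaccessible. So $\BB_\beta$ is an initial part of $\BB_\alpha$. The quotient of $\PP_\alpha$ by $G_\beta$ is
$$\TT_{\beta\alpha}=\MM_{\beta\alpha}*\dot\BB_{\beta\alpha},$$
where $\BB_{\beta\alpha}$ is the quotient of $\BB_\alpha$. For $\beta\leq\gamma\leq\alpha$, $\TT_{\beta\alpha}$ is equivalent to $\TT_{\beta\gamma}*\dot\TT_{\gamma\alpha}$. Call a condition {\em pure} if its stem is empty. We note two features of this factorization.

\begin{itemize}
\item[(i)] Let $t\in\TT_{\beta\gamma}$, and let $\dot s$ name a pure condition in $\TT_{\gamma\alpha}$. There is a condition $t*\dot s\in\TT_{\beta\alpha}$, with the stem of $t$, which projects to $t$ and forces $\dot s$ into the generic filter. Indeed, the measure one sets of $\dot s$ have fewer than $\kappa_\gamma$ possible values, so we may intersect them.

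\item[(ii)] A condition in $\TT_{\beta\alpha}$ whose stem lies below $\gamma$ can be put into the form $t*\dot s$ by shrinking its measure one sets. Indeed, by Claim 10(a), the projection of its $\BB$-part to $\BB_{\beta\gamma}$ can be made an $\MM_{\beta\gamma}$-name.
\end{itemize}

\begin{lemma}\label{iter}
Let $\beta\leq\alpha\leq\delta$. The following hold in $V[G_\beta]$.

{\rm(1)} Let $X\prec H_\chi$ be countable, where $\chi$ is large and $X$ contains the iteration, $G_\beta$, and $\alpha$. Every pure $p\in X\cap\TT_{\beta\alpha}$ has a pure extension which forces $X[\dot G]\cap\omega_1=X\cap\omega_1$.

{\rm(2)} $\TT_{\beta\alpha}$ is stationary preserving.
\end{lemma}

\pf\ of Theorem \ref{upper} from Lemma \ref{iter}. Let $G$ be $\PP_\delta$-generic. In $V[\vec u]$, $\delta$ is inaccessible and every $\BB_\alpha$ preserves $\omega_1$. So the iteration takes direct limits at $\delta$ and at all points of cofinality $\omega_1$, and $\BB_\delta$ has the $\delta$-c.c. Hence every subset of $\omega_1$ in $V[G]$ has a $\BB_\alpha$-name for some $\alpha<\delta$. By Claim 10, it lies in some $V[G_\alpha]$ with $\alpha<\delta$. In particular $\delta$ is not collapsed, and so it becomes $\omega_2$.

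Let $A\subseteq\omega_1$ be in $V[G]$, and suppose that a stationary preserving forcing $\mathbb Q\in V[G]$ forces $\varphi(A)$. Let $\alpha$ be a stage at which $\varphi$ and a name for $A$ are handed out.

Suppose that $b_\alpha\notin G_\alpha$. Then $V[G_{\alpha+1}]$ is a $\Col(\omega_1,2^{\kappa_\alpha})$-extension of $V[G_\alpha]$. Over it, $\TT_{\alpha+1,\delta}*\dot{\mathbb Q}$ is stationary preserving and forces $\varphi(A)$, below a suitable condition. By the homogeneity of the collapse, $(\dagger)$ holds in $V[G_\alpha]$, a contradiction.

So $b_\alpha\in G_\alpha$, and $\varphi(A)$ holds in $V[G_{\alpha+1}]$. By Lemma \ref{iter}(2), it holds in $V[G]$. \done{Theorem \ref{upper}}

\bigskip
\pf\ of Lemma \ref{iter}. We use induction on $\alpha$, for all $\beta$ at once. Write $\nu=X\cap\omega_1$.

First, (2) follows from (1) and the induction hypothesis. Given a condition, write it by (ii) as $t*\dot s$ with $t\in\TT_{\beta\gamma}$, where $\gamma\geq\beta$ is least above its stem. The forcing $\TT_{\beta\gamma}$ is stationary preserving: this follows from the induction hypothesis, as a single step is a lottery sum of stationary preserving forcings. In $V[G_\gamma]$, apply (1) to the pure condition $s$ and to an $X$ with $X\cap\omega_1$ in a given stationary set. The resulting condition forces $X\cap\omega_1$ into every club with a name in $X$.

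Next, if $\gamma\in X$, then (1) for $(\beta,\gamma)$ and for $(\gamma,\alpha)$ gives (1) for $(\beta,\alpha)$, by (i) and (ii). So the successor step reduces to the following claim.

\claim{11} (1) holds for $\TT_{\beta,\beta+1}$.

\pf. Work in $V[G_\beta]$, to which $U=U_\beta$ and the embedding $j$ of stage $\beta$ extend. Write $\kappa=\kappa_\beta$. A pure condition amounts to a set in $U$ and a function $h$ with $h(u)\in\RR_u$. A name $\tau$ for a countable ordinal amounts to a family of $\RR_u$-names $\tau_u$. We must show that for $U$-almost all $u$,
\begin{equation}\label{goal}
\mbox{some $q\leq h(u)$ forces $\tau_u<\nu$ for all $\tau\in X$.}
\end{equation}

Suppose first that $b_\beta\notin G_\beta$, so that $\RR_u$ is countably closed. For $u\in\bigcap(U\cap X)$, the model $X_u=\{f(u)\colon f\in X\}$ has $X_u\cap\omega_1=\nu$. Any $X_u$-generic $q\leq h(u)$ works.

Now suppose that $b_\beta\in G_\beta$. Let $\Sigma$ be the set of all families $(\tau_u)$ of nice names for countable ordinals, so that $|\Sigma|\leq2^\kappa$. For $\tau\in\Sigma$, the value $\tau^*$ of $j(\tau)$ at $\dot\RR$ is an $\RR$-name for a countable ordinal. Let $r=j(h)(\dot\RR)\in\RR$. Let $S$ be the set of countable $x\subseteq\Sigma\cup\omega_1$ with $x\cap\omega_1\in\omega_1$ such that no $q\leq r$ forces $\tau^*<x\cap\omega_1$ for all $\tau\in x\cap\Sigma$.

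Suppose that $S$ is stationary. Forcing with $\Col(\omega_1,2^\kappa)$ keeps $S$ stationary and gives $\Sigma$ size $\aleph_1$. So $S$ turns into a stationary subset of $\omega_1$, which $\mathbb S$ then preserves. Hence in an $\RR$-extension through $r$, some $x\in S$ is closed under the map sending $\tau$ to the value of $\tau^*$. Some $q\leq r$ forces this, which contradicts $x\in S$.

So $S$ is nonstationary. For $x\notin S$ we have $j(x)=j''x$, and the witness $q$ lies in the target model. By \L o\'s's theorem, there are thus club many $x$ such that, for $U$-almost all $u$, some $q\leq h(u)$ forces $\tau_u<x\cap\omega_1$ for all $\tau\in x\cap\Sigma$. This statement does not mention $j$, so $X$ contains such a club. Taking $x=X\cap(\Sigma\cup\omega_1)$ gives (\ref{goal}). \done{Claim 11}

\bigskip
Now let $\alpha$ be a limit. If $\cf(\alpha)\leq|\PP_\gamma|$ for some $\gamma<\alpha$, then $\cf(\alpha)\leq\omega_1$ in $V[G_{\gamma+1}]$. Otherwise $\alpha$ is inaccessible and $|\PP_\gamma|<\alpha$ for all $\gamma<\alpha$. So by increasing $\beta$ we may assume that in $V[G_\beta]$ either $\cf(\alpha)=\omega$, or $\cf(\alpha)=\omega_1$, or this last alternative holds.

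Call a condition {\em normal} if its $\BB$-part is forced to be the infimum of its projections to the earlier algebras (when $\cf(\alpha)=\omega$), or is forced to lie in $\BB_{\gamma'}$ for a fixed $\gamma'<\alpha$, its {\em bound} (in the other two cases).

\claim{12} Let $\beta\leq\gamma<\alpha$. In $V[G_\gamma]$, every pure condition in $\TT_{\gamma\alpha}$ has a pure normal extension which decides a given name for an ordinal below $\omega_1^V$.

\pf. If $\cf(\alpha)=\omega$, then the infima of threads are dense in $\BB_{\gamma\alpha}$. In the other two cases, the induction hypothesis and Claim 10 show that no earlier algebra gives $\alpha$ cofinality $\omega$, and so $\BB_{\gamma\alpha}$ is the direct limit. Extend the $\BB$-part to a name for an element of the relevant dense set which decides the given name. The value decided is an $\MM_{\gamma\alpha}$-name for a countable ordinal, and Claim 10(a) lets us decide it by a direct extension. In the direct limit cases we also fix a bound, by Claim 10(a) if $\cf(\alpha)=\omega_1$ and by Claim 10(b) otherwise. \done{Claim 12}

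\bigskip
Let $\beta=\beta_0<\beta_1<\cdots$ be elements of $X$ which are cofinal in $X\cap\alpha$, and let $\beta_\omega$ be their supremum. Let $(\tau_n\colon n<\omega)$ list the names in $X$ for countable ordinals. Using Claim 12 and (ii), choose $\TT_{\beta\beta_n}$-names $\dot p_n,\dot t_n\in X$ such that the following is forced:
\begin{itemize}
\item $p_n\in\TT_{\beta_n\alpha}$ is pure and normal, and it decides $\tau_n$;
\item $p_n=t_n*\dot s_n$ with $t_n\in\TT_{\beta_n\beta_{n+1}}$;
\item $p_0\leq p$ and $p_{n+1}\leq s_n$.
\end{itemize}

Next choose pure $q_n\in\TT_{\beta\beta_n}$ forcing $X[\dot G_{\beta_n}]\cap\omega_1=\nu$. The condition $q_0$ is trivial. Given $q_n$, apply the induction hypothesis in $V[G_{\beta_n}]$ to $X[G_{\beta_n}]$ and $t_n$. This gives a pure $t_n'\leq t_n$, and we let $q_{n+1}=q_n*\dot t_n'$.

Define a pure $q\in\TT_{\beta\alpha}$ as follows. Below $\beta_\omega$, its measure one sets are those of the $q_n$. On $[\beta_\omega,\alpha)$, they are the intersections of all possible values of the sets of the $\dot p_n$. Its $\BB$-part is the infimum of the $\BB$-parts of the $q_n$. These form a thread and $\cf(\beta_\omega)=\omega$, so the infimum is nonzero.

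Let $G$ be generic with $q\in G$. We check that each $p_n$ is in $G$. For its $\MM$-part this holds by construction. Since $t_k\in G$ for all $k\geq n$, the projection of its $\BB$-part to each $\BB_{\beta_k}$ is in $G$. It remains to see that the $\BB$-part is the infimum of these projections. If $\cf(\alpha)=\omega$, this is normality, as $\beta_\omega=\alpha$. In the other cases, the bound of $p_n$ lies in $X[G_{\beta_n}]\cap\alpha$, and this set is contained in $\beta_\omega$. When $\cf(\alpha)=\omega_1$ the reason is that $X[G_{\beta_n}]\cap\omega_1=\nu$, and when $\alpha$ is inaccessible it is that $|\PP_{\beta_n}|<\alpha$.

So $p\in G$, and the value of $\tau_n$ is the one decided by $p_n$. This value lies in $X[G_{\beta_n}]\cap\omega_1=\nu$. Thus $q$ is as required in (1). \done{Lemma \ref{iter}}

\section{A question.}

Theorem \ref{lower} relativizes to sets of size $\aleph_1$, but for larger sets we have only Corollary \ref{allX}. The following has no bearing on consistency strength, and we leave it open.

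\bigskip\noindent
{\bf Question.} Does $\BMM$ imply that every set belongs to an inner model with an inaccessible limit of strong cardinals?

\end{document}
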